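\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\l}{\lambda}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\bu}{\mathbf u}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\hhat}{\widehat h}
\newcommand{\sump}{\sideset{}{'}\sum}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Variation of the canonical height of a subvariety]{Variation of the canonical height of a subvariety in a family of endomorphisms}
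\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an endomorphism of degree at least $2$ of $\bP^N$ over $\Qbar(t)$, and let $Z$ be a subvariety. We prove that
$\hhat_{f_\l}(Z_\l)=\hhat_f(Z)\,h(\l)+O(\log\log h(\l))$ as $h(\l)\to\infty$, and that the error is bounded when $Z$ is a point. For subvarieties the error need not be bounded: we construct a family and a line for which it infinitely often exceeds $\log\log h(\l)$ divided by any fixed iterated logarithm of $h(\l)$. Thus Tate's theorem on the variation of the canonical height fails for curves, and our error term is essentially optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an endomorphism of degree $d\ge2$ of $\bP^N$ defined over $\Qbar(t)$, and let $Z\subseteq\bP^N$ be a subvariety of dimension $r$ defined over the same field. For all but finitely many $\l\in\Qbar$, setting $t=\l$ gives an endomorphism $f_\l$ of degree $d$ and a cycle $Z_\l$. We have the canonical heights $\hhat_{f_\l}(Z_\l)$ of Call--Silverman \cite{CS} and Zhang \cite{Zhang}, and the canonical height $\hhat_f(Z)$ on the generic fiber. We study the size of
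\[
\cE(\l):=\hhat_f(Z)\,h(\l)-\hhat_{f_\l}(Z_\l).
\]

Suppose first that $Z$ is a point. For sections of elliptic surfaces, Tate \cite{Tate} proved that the analogous error is bounded. Call and Silverman \cite[Theorem~4.1]{CS} proved $\cE(\l)=o(h(\l))$ and asked whether Tate's theorem extends to dynamics. Boundedness was obtained by Ingram for polynomials \cite{In1}, by Ghioca, Hsia and Tucker for certain rational maps with a superattracting fixed point \cite{GHT}, and by Ghioca and Mavraki \cite{GM} for the degenerating family $(z^d+t)/z$. DeMarco and Mavraki \cite{DM} proved it for all rational maps of $\bP^1$, provided the point lies in the Fatou set at every place of the function field. Without any hypothesis, Ingram \cite{In2} proved $\cE(\l)=O(h(\l)^{1/2})$. For subvarieties of arbitrary dimension, Gauthier and Vigny \cite{GV} proved $\cE(\l)=o(h(\l))$; see also \cite{In3} and \cite[Appendix~A]{MS}. Most of these papers allow any base curve. As in \cite{GM}, our base is the projective line.

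Our main result is the following.

\begin{theorem}\label{main}
There is a constant $C$, depending only on $f$ and $Z$, such that for all but finitely many $\l\in\Qbar$ we have
\[
-C\ \le\ \hhat_f(Z)\,h(\l)-\hhat_{f_\l}(Z_\l)\ \le\ C\log\log\bigl(16+h(\l)\bigr).
\]
If $Z$ is a point of $\bP^N(\Qbar(t))$, then the right-hand side can be replaced by $C$.
\end{theorem}

The last assertion contains the main theorem of \cite{GM}. The first applies, for example, to the critical height of a family of endomorphisms of $\bP^N$.

One would expect the error to be bounded for every $Z$. This is false, and the double logarithm is essentially the true order of magnitude. Write $\log_{(m)}$ for the $m$-fold iterated logarithm.

\begin{theorem}\label{sharp}
There exist an endomorphism $f$ of some $\bP^N$ over $\Q(t)$, a line $Z\subset\bP^N$ over $\Q(t)$, and positive integers $\l_i\to\infty$ such that for every $m\ge1$ and all sufficiently large $i$,
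\[
\hhat_f(Z)\,h(\l_i)-\hhat_{f_{\l_i}}(Z_{\l_i})\ \ge\ \frac{\log\log h(\l_i)}{\log_{(m)}h(\l_i)}.
\]
In particular, $\l\mapsto\hhat_{f_\l}(Z_\l)$ is not a Weil height for any $\mathbb R$-divisor on $\bP^1$.
\end{theorem}

The dimension and the degree in this example are large, and we have not tried to reduce them.

As in \cite{GM,DM}, we write $\cE$ as a sum of local terms, and the difficulty arises when $\l$ is $v$-adically close to a bad parameter, say $0$. Purely local arguments cannot suffice there, by the examples of DeMarco and Okuyama \cite{DO}. We apply the product formula in the bad fiber itself; a related use of arithmetic to control a potential appears in \cite{JR}. This bounds by $O(\kappa)$ the sum of the averages of the local terms over the circles $|t-\l|_v=|\l|_v^\kappa$. It remains to pass from a circle to its center. For a point, the Schwarz lemma does this with $\kappa$ bounded. For a subvariety, we cut $Z$ by generic hypersurfaces attached to Gromov's orbit embedding \cite{Gromov}. An estimate of Eisenstein type (compare \cite{DR}) shows that most intersection points move analytically from the circle to its center, and $\kappa\asymp\log\log h(\l)$ suffices.

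Theorem~\ref{sharp} exploits the points which do not move analytically. Suppose that $S(t)$ has a simple zero $t_0$ which is $p$-adically small. The function $\log\max\{|S(t)|^{1/q},|t|\}$ is then about $q$ times more negative at $t_0$ than at $0$, and the product formula only sees the value at $0$. We embed a counter machine, in the sense of Minsky \cite{Minsky}, in an endomorphism so as to create this effect at many primes at once.

We fix notation in Section~\ref{notation} and decompose $\cE$ in Section~\ref{generic}. In Section~\ref{reductions} we reduce Theorem~\ref{main} to Proposition~\ref{key}, which is proved for points in Section~\ref{points} and in general in Section~\ref{proof}. Sections~\ref{example} and \ref{proofsharp} prove Theorem~\ref{sharp}.

\section{Notation}\label{notation}

\subsection{Generalities}
Let $e=\deg Z$ and let $\cZ$ be the closure of $Z$ in $\mathbb A^1\times\bP^N$. Choose a number field $K$, a homogeneous lift $F$ of $f$ with coefficients in $K[t]$, and a Chow form of $Z$ whose coefficients are coprime elements of $K[t]$. Enlarging $K$, choose a finite set $\Sigma\subset K$ such that for $t\notin\Sigma$ the map $F_t$ has no nontrivial zero and $\cZ\to\mathbb A^1$ is smooth on a dense subset of $Z_t$. Implied constants, and the letter $C$, whose value may change, depend only on these data. Homogeneous coordinates of $x\in\bP^N$ are denoted by $X$.

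\subsection{Absolute values and averages}
The symbol $\sum_v$ denotes the sum over the places of $K$ with weights $[K_v:\Q_v]/[K:\Q]$. If the summand involves $\l\in\Qbar$, we also average over the $K$-embeddings of $K(\l)$ in $\C_v$. Norms of vectors are Euclidean at archimedean places and maximum norms otherwise. We fix sufficiently large numbers $c_v\ge0$, almost all zero, with $c_v\ge3$ for archimedean $v$.

Let $\bu$ be a finite set of variables. At an archimedean place they are independent centered complex Gaussians, scaled so that $\E\log|u|=0$, where $\E$ is expectation. At a nonarchimedean place they are units in a complete algebraically closed extension, with residues algebraically independent over the residue field of the data being considered, and $\E$ is evaluation. Thus $\E\log|u\cdot Y|=\log\|Y\|$ for a vector $u$ of such variables. If $0\ne a\in K[\bu]$ has lexicographic leading coefficient $a_0$, then $\E\log|a|_v\ge\log|a_0|_v$. Hence
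\begin{equation}\label{product}
\sum_v\E\log|a|_v\ge0.
\end{equation}
Similarly, the mean of a function on a nonarchimedean circle is its value at a generic point of that circle. We write $\cM_\kappa$ for the mean on $|t-\l|_v=|\l|_v^\kappa$.

\subsection{Resultants}
Let $\Res(P_0,\dots,P_r)$ be the resultant on $Z$ of forms $P_i$, normalized to be multiplicative and to equal our Chow form on linear forms; see \cite[\S\S1.3--1.4]{DKS}. It is a polynomial over $K[t]$ in the coefficients of the $P_i$, vanishing exactly when they have a common zero on $Z_t$. If $P_1,\dots,P_r$ cut out on $Z_t$ the cycle $[X_1]+\dots+[X_Q]$, with $\|X_j\|=1$, the Poisson formula reads
\begin{equation}\label{poisson}
\log|\Res(P_0,\dots,P_r)|=\deg P_0\cdot\E_{u}\log|\Res(u\cdot X,P_1,\dots,P_r)|+\sum_j\log|P_0(X_j)|.
\end{equation}
Put $\|P\|=\sup_{\|X\|=1}|P(X)|$. Using \eqref{poisson} in each argument in turn gives, for $|t|_v\le1$,
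\begin{equation}\label{upper}
\log|\Res(P_0,\dots,P_r)|\le C\Bigl(\prod_i\deg P_i\Bigr)\Bigl(c_v+\sum_i\frac{\log^+\|P_i\|}{\deg P_i}\Bigr).
\end{equation}

\subsection{Canonical heights}
The height of a cycle is the height of its Chow form, and $\hhat_f(Z)=\lim d^{-n(r+1)}h(f^n_*Z)$, over $\Qbar$ and over $\Qbar(t)$ alike. A Chow form of $f^n_*Z$ is
\[
R_n=\Res(u_0\cdot F^n,\dots,u_r\cdot F^n)\in K[t,\bu].
\]
For a vector $G$ of forms of degree $D$ without common zero on $Z_t$, put
\[
E_v[G](t)=D^{-r-1}\,\E\log|\Res(u_0\cdot G,\dots,u_r\cdot G)|_v .
\]

\section{Canonical height on the generic fiber}\label{generic}

Put $g(t,x)=\log\|F_t(X)\|-d\log\|X\|$ and
\[
\Lambda_v(t)=c_v+\log^+|t|_v+\sum_{b\in\Sigma}\log^+|t-b|_v^{-1}.
\]
The Nullstellensatz gives $|g|\ll\Lambda_v$ and $|E_v[X]|\ll\Lambda_v$. Moreover
\begin{equation}\label{escape}
d^{-n}\log\|F^n(X)\|=\log\|X\|+\sum_{i<n}d^{-i-1}g(t,f_t^i(x)).
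\end{equation}
Changing one argument at a time in \eqref{poisson}, we see that $E_v=\lim E_v[F^n]$ exists off $\Sigma$, with
\begin{equation}\label{tail}
|E_v-E_v[F^n]|\ll d^{-n}\Lambda_v,\qquad |E_v|\ll\Lambda_v .
\end{equation}
The same argument at the places of $\Qbar(t)$ shows that the limits
\[
\gamma_b=\lim d^{-n(r+1)}\ord_{t=b}R_n,\qquad \gamma_\infty=\lim d^{-n(r+1)}\deg_tR_n
\]
exist. Also $\ord_{t=b}R_n=0$ for $b\notin\Sigma$. Therefore $\hhat_f(Z)=\gamma_\infty-\sum_{b\in\Sigma}\gamma_b$.

\begin{prop}\label{decomposition}
For $\l\notin\Sigma$ we have $\cE(\l)=\sum_v\Delta_v(\l)$, where
\[
\Delta_v(t)=\hhat_f(Z)\log^+|t|_v+\sum_{b\in\Sigma}\gamma_b\log|t-b|_v-E_v(t).
\]
\end{prop}

\begin{proof}
The height of $R_n(\l,\cdot)$ differs from $\sum_v\E\log|R_n(\l,\bu)|_v$ by at most a constant times its degree, which is $O(d^{nr})$. So $\hhat_{f_\l}(Z_\l)=\sum_vE_v(\l)$. Now apply the product formula to each $\l-b$.
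\end{proof}

\section{Reductions}\label{reductions}

By \eqref{tail}, $\Delta_v=O(c_v)$ unless $|t|_v>e^{c_v}$ or $|t-b|_v<e^{-c_v}$ for some $b\in\Sigma$. In these regions $\Delta_v$ equals $\gamma_\infty\log|t|_v-E_v$, respectively $\gamma_b\log|t-b|_v-E_v$, up to $O(c_v)$. We may replace $t$ by $1/t$ or $t-b$ and clear denominators by powers of the new variable. So it suffices to study
\[
\Delta^0_v(t)=\gamma_0\log|t|_v-E_v(t)\qquad\text{on}\qquad U_v=\{0<|t|_v<e^{-c_v}\}.
\]
Let $\sum'_v$ be the part of $\sum_v$ where $\l\in U_v$, and put $L=\log(1/|\l|_v)$. For such terms, $\Lambda_v\ll L$ on the disc $|t-\l|\le|\l|^2$.

\begin{lemma}\label{mean}
Let $0\ne a\in K[t,\bu]$ and $H\ge1$. Suppose that $\E\log|a(t,\bu)|_v\le Hc_v$ for all $v$ and all $|t|_v\le1$. Then
\[
\delta_v(t)=Hc_v+(\ord_{t=0}a)\log|t|_v-\E\log|a(t,\bu)|_v
\]
is nonnegative on the unit disc, and $\sum'_v\cM_\kappa\delta_v\ll\kappa H$ for $\kappa\ge2$.
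\end{lemma}

\begin{proof}
The function $\delta_v$ extends superharmonically across $0$, so it is nonnegative by the maximum principle. Applying \eqref{product} to the lowest coefficient of $a$ in $t$ gives $\sum_v\delta_v(0)\ll H$.

Let $m(\rho)$ be the mean of $\delta_v$ on $|t-\l|=\rho$; it is concave in $\log\rho$. If $v$ is nonarchimedean, then $m(1)\ge0$ and $m(|\l|)\le\delta_v(0)$, whence $m(|\l|^\kappa)\le\kappa\delta_v(0)$. If $v$ is archimedean, then $m(1/2)\ge0$, and the Poisson kernel gives $m(2|\l|)\le3\delta_v(0)$. As $|\l|\le1/16$, we obtain $m(|\l|^\kappa)\le6\kappa\delta_v(0)$.
\end{proof}

By \eqref{upper} the lemma applies to $R_n$ with $H=Cd^{n(r+1)}$. Letting $n\to\infty$ gives
\begin{equation}\label{shallow}
\Delta_v^0\ge-Cc_v\ \text{ on the unit disc},\qquad \sump_v\cM_\kappa\Delta_v^0\le C\kappa .
\end{equation}
In particular,
\begin{equation}\label{lower}
\Delta_v(t)\ge-Cc_v\quad\text{for all $v$ and all $t\notin\Sigma$}.
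\end{equation}
This proves the lower bound in Theorem~\ref{main}. The upper bounds follow from the next result.

\begin{prop}\label{key}
We have $\sum'_v\Delta_v^0(\l)\le C\log\log(16+h(\l))$. If $Z$ is a point of $\bP^N(\Qbar(t))$, then $\sum'_v\Delta_v^0(\l)\le C$.
\end{prop}

\section{The case of a point}\label{points}

Let $A(t)$ be coprime polynomial coordinates of $Z$ and put $A_n=F^n(A)$, so that $E_v[F^n]=d^{-n}\log\|A_n\|$. Fix $v$ with $\l\in U_v$. Let $\omega(\rho)$ be the mean of $E_v-E_v(\l)$ on $|t-\l|=\rho$, and define $T_n(\rho)$ in the same way from $\log\|A_n\|$. Both are nonnegative and nondecreasing. By \eqref{tail} there is $C_1\ge2$ such that
\[
\omega(\rho)\le C_1L,\qquad |T_n(\rho)-d^n\omega(\rho)|\le C_1L\qquad(\rho\le|\l|^2).
\]

\begin{lemma}\label{halving}
For $\kappa=2+(3d+1)C_1$ we have $\omega(|\l|^\kappa)\le\frac12\omega(|\l|^2)$.
\end{lemma}

\begin{proof}
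We may assume $\omega(|\l|^2)>0$. Choose $n$ with $3C_1L\le d^n\omega(|\l|^2)\le3dC_1L$, so that $T:=T_n(|\l|^2)\le(\kappa-2)L$. After dividing $A_n$ by a nowhere vanishing analytic function, we have $\|A_n\|\le1$ on $|t-\l|<|\l|^2$ and $\|A_n(\l)\|=e^{-T}$. Indeed, a constant works at a nonarchimedean place. At an archimedean place we use the function whose logarithmic modulus is the harmonic extension of $\log\|A_n\|$ from the boundary.

By the Schwarz lemma, on $|t-\l|<|\l|^2e^{-T}$ we have $\|A_n\|\le e^{-T}$ in the first case and $\|A_n\|\le3e^{-T}$ in the second. So $T_n(|\l|^\kappa)\le L$, and $d^n\omega(|\l|^\kappa)\le(C_1+1)L\le\frac32C_1L$.
\end{proof}

Since $\log|t|$ is harmonic on these discs, the lemma says that
$\Delta_v^0(\l)\le2\cM_\kappa\Delta^0_v-\cM_2\Delta_v^0$. Together with \eqref{shallow}, this proves the second assertion of Proposition~\ref{key}.

\section{Proof of our main result}\label{proof}

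\subsection{Telescoping}
Let $G_n=X\otimes F(X)\otimes\dots\otimes F^n(X)$, of degree $D_n=1+d+\dots+d^n$. By \eqref{escape},
\[
\chi_n:=D_{n+1}^{-1}\log\|G_{n+1}\|-D_n^{-1}\log\|G_n\|
\]
is a linear combination of $g\circ f^i$, $0\le i\le n$, with coefficients $O(d^{-n})$. Likewise $|E_v-E_v[G_n]|\ll(n+1)d^{-n}\Lambda_v$. By \eqref{poisson}, $E_v[G_{n+1}]-E_v[G_n]$ is a sum of $r+1$ terms of the form
\[
I(t)=\frac eQ\,\E\sum_{\xi\in\cC(t)}\chi_n(\xi),\qquad \cC=\cZ\cap\{u_1\cdot G_{n_1}=\dots=u_r\cdot G_{n_r}=0\}.
\]
Here $n_i\in\{n,n+1\}$, $Q=e\prod D_{n_i}$, and $\cC(t)$ is the fiber over $t$. For each $t\notin\Sigma$, Bertini's theorem shows that almost surely this fiber consists of $Q$ points, at which $\cC\to\mathbb A^1$ is \'etale and $\cZ\to\mathbb A^1$ is smooth.

\begin{prop}\label{deep}
There is $B\ge2$ such that for all integers $n\ge0$ and $\kappa\ge1$,
\[
\sump_v|I(\l)-\cM_{B\kappa}I|\ll(n+1)^2d^{-\min\{n,\kappa\}}.
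\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{key}, assuming Proposition~\ref{deep}]
For $\kappa$ larger than a constant, $E_v[G_0]$ varies by $O(c_v)$ on $|t-\l|\le|\l|^{B\kappa}$. Also $\sum_v\Lambda_v(\l)\ll1+h(\l)$. So \eqref{shallow} gives, for every $n'\ge1$,
\[
\sump_v\Delta_v^0(\l)\le C\Bigl(\kappa+\sum_{n<n'}(n+1)^2d^{-\min\{n,\kappa\}}+n'd^{-n'}(1+h(\l))\Bigr).
\]
Take $n'=\lceil2\log_2(16+h(\l))\rceil$ and $\kappa=\lceil3\log_2n'+C\rceil$.
\end{proof}

For the rest of this section we fix $n$ and $\kappa$, and put $m=\max\{n-\kappa,0\}$. Constants do not depend on $n$ or $\kappa$. We will bound the number of badly behaved points of $\cC(t)$ by arithmetic at level $m$ rather than level $n$, which gains the factor $d^{m-n}$.

\subsection{Charts}
We use the inverse function theorem in the following form. Let $h$ be an analytic map from the open unit ball of a space of bounded dimension to that space. If $\|h-h(0)\|\le H$ and $|\det Dh(0)|\ge\rho$, with $\rho\le1\le H$, then $h$ has an analytic inverse on the ball about $h(0)$ of radius $c\rho^2H^{-C}$. Here $c>0$, and $c=1$ in the nonarchimedean case.

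Let $\dist$ be the chordal distance on projective space, and put
\[
d_j(\xi,\xi')=\max\{|t-t'|,\ \dist(G_j(\xi),G_j(\xi'))\}
\]
for points $\xi=(t,x)$ and $\xi'=(t',x')$ of $\cZ$. Let $t$ be small, so that $\Lambda_v(t)\ll\log(1/|t|)$. On $|t'-t|\le|t|^2$ the map $f$ is $|t|^{-C}$-Lipschitz in both variables, and so $d_j\le d_{j+1}\le|t|^{-C}d_j$.

A \emph{$j$-chart of size $\rho$} at $\xi$ is an analytic map $\Theta(z)=(t+az_0,x(z))$ to $\cZ$, defined on the open unit ball with coordinates $z=(z_0,z')=(z_0,\dots,z_r)$, such that
\[
d_j(\Theta(z),\xi)\le|t|^2\|z\|,\qquad|a|\ge\rho,\qquad
\liminf_{z'\to0}\frac{d_j(\Theta(0,z'),\xi)}{\|z'\|}\ge\rho .
\]
Let $\rho_j(\xi)$ be the supremum of the sizes. Rescaling $z$ shows that
\begin{equation}\label{charts}
|t|^C\rho_j(\xi)\le\rho_{j+1}(\xi)\le|t|^{-C}\rho_j(\xi).
\end{equation}
All of this also applies to the $t$-adic absolute value.

Adjoin further vectors $\ell_0,\dots,\ell_r$ to $\bu$, and put $Y=G_m/(\ell_0\cdot G_m)$ and $y_i=\ell_i\cdot Y$. Fix forms $P_1,\dots,P_{N-r}$ over $K[t]$ which vanish on $Z$ and have generically independent differentials along it. The form
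\[
J=(\ell_0\cdot G_m)\,\det\frac{\partial(P_1,\dots,P_{N-r},\ell_0\cdot G_m,\dots,\ell_r\cdot G_m)}{\partial X}
\]
has degree $O(d^m)$ and does not vanish identically on $Z$. Where $J\ne0$, the functions $t,y_1,\dots,y_r$ are local coordinates on $\cZ$. The Taylor coefficients $a_\alpha(\xi)$ of $Y$ in these coordinates are vectors of rational functions of $\xi$. Put
\[
\theta(\xi)=\sup_\alpha\frac{\log^+\|a_\alpha(\xi)\|}{|\alpha|+1},\qquad c'_v=c_v+\log^+\|\bu\| .
\]
Note that $\E c'_v\ll(n+1)c_v$.

\begin{lemma}\label{theta}
There are positive integers $A$ and $C_2$ with the following properties.
\begin{enumerate}
\item If $t$ is small and $\|\bu\|\le|t|^{-C}$, then $\log(1/\rho_m(\xi))\ll\theta(\xi)+\log(1/|t|)$.
\item If $|t|\le1$ and $\|X\|=1$, then $\theta(\xi)\le-C_2\log|J(t,X)|+Cd^mc'_v$.
\item If $\bu$ is algebraically independent over $K$, then each $t^{A\kappa(|\alpha|+1)}a_\alpha$ is regular at $t=0$ on every branch of $\cC$ that dominates the $t$-line.
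\end{enumerate}
\end{lemma}

\begin{proof}
(1) Substitute $(t,y)+\sigma z$ in the Taylor series of $Y$, where $\log(1/|\sigma|)$ is a large constant multiple of $\theta(\xi)+\log(1/|t|)$. This gives an $m$-chart. The lower bound for its size follows from $\ell_0\cdot Y=1$ and $\ell_i\cdot Y=y_i$.

(2) On the unit ball about $(t,X)$, the map with components $t$, $P_i$, $\ell_i\cdot G_m$ is bounded by $\exp(Cd^mc_v')$. Its Jacobian at $(t,X)$, and also $\ell_0\cdot G_m(t,X)$, have absolute value at least $|J|\exp(-Cd^mc'_v)$. Invert this map, and restrict the inverse to the locus where the $P_i$ vanish and $\ell_0\cdot G_m$ is constant. Cauchy's estimates give the bound.

(3) Work $t$-adically. A branch is a point $\xi$ whose coordinates are Puiseux series over $\overline{K(u_1,\dots,u_r)}$. For each $i$ choose a largest coordinate of $G_{n_i}(\xi)$, and let $u_i^*$ be the corresponding entry of $u_i$. The derivations $t\partial_t$ and $\partial/\partial u_i^*$ do not lower the order of a Puiseux series. Hence the Taylor expansion of $\xi$ under $t\mapsto t+tz_0$, $u_i^*\mapsto u_i^*+z_i$ is an analytic map $\Theta_0$ on the open unit ball with $d_{n+1}(\Theta_0(z),\xi)\le\|z\|$. The equations of $\cC$ give $|z_i|\le d_{n+1}(\Theta_0(z),\xi)$ for $i\ge1$. So $\Theta_0(t^2z)$ is an $(n+1)$-chart of size $|t|^3$.

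By \eqref{charts} there is an $m$-chart $\Theta$ of size $|t|^{C\kappa}$. The $\ell_i$ are generic over its field of definition. Therefore $\|Y\circ\Theta\|\le1$, and the Jacobian of $(t,y)\circ\Theta$ at $0$ has absolute value at least $|t|^{C\kappa}$. By the inverse function theorem, $Y$ is bounded by $1$ on a ball of radius $|t|^{A\kappa}$ in the coordinates $(t,y)$. This gives (3).
\end{proof}

\subsection{Counting the bad points}
For $0<|t|\le1$ put
\[
\psi(t)=\sum_{\xi\in\cC(t)}\max\{0,\ \theta(\xi)-A\kappa\log(1/|t|)\}.
\]

\begin{lemma}\label{psi}
For $\kappa'\ge2$ we have $\sum'_v\cM_{\kappa'}\E\psi\ll\kappa'(n+1)Qd^m$.
\end{lemma}

\begin{proof}
Let $a=\Res(J,u_1\cdot G_{n_1},\dots,u_r\cdot G_{n_r})\ne0$ and $\tilde a=t^{-\ord_{t=0}a}a$. Fix $\bu$, algebraically independent over $K$. By Lemma~\ref{theta}(2), \eqref{poisson} and \eqref{upper},
\begin{equation}\label{psibound}
\psi+C_2\log|a|\le CQd^mc'_v
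\end{equation}
on the unit disc, outside a finite set.

Define $\psi_M$ like $\psi$, using only $|\alpha|\le M$. It is the sum over the fiber of
\[
\max_{|\alpha|\le M}\frac{\log^+\|t^{A\kappa(|\alpha|+1)}a_\alpha\|}{|\alpha|+1}.
\]
So it is subharmonic outside a finite set. At a nonarchimedean place, Gauss's lemma shows that it is a positive multiple of the logarithmic norm of a vector of rational functions of $t$. The function $\psi_M+C_2\log|\tilde a|$ is bounded above near $0$ by Lemma~\ref{theta}(3), and near the other exceptional points by \eqref{psibound}. By the maximum principle it is at most $CQd^mc'_v$ on the unit disc.

Let $M\to\infty$ and take expectations. By \eqref{upper}, Lemma~\ref{mean} applies to $a$ with $H=C(n+1)Qd^m$, and we have shown that $\E\psi\le C_2\delta_v+CHc_v$.
\end{proof}

\begin{lemma}\label{compare}
There is $B$ such that, if $\l\in U_v$ and $|t-\l|=|\l|^{B\kappa}$, then
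\[
|I(t)-I(\l)|\ll(n+1)d^{-n}\Bigl(\frac{\E\psi(t)}{\kappa Q}+(n+1)c_v\Bigr).
\]
\end{lemma}

\begin{proof}
We have $|\chi_n|\ll(n+1)d^{-n}L$. At an archimedean place we may therefore assume $L\ge n$. Since $\E\|\bu\|^2\le C^{n+1}$, we then have $\|\bu\|\le|t|^{-C}$ outside an event of probability $|t|^2$, which we discard.

All but $O(\psi(t)/\kappa L)$ points $\xi\in\cC(t)$ satisfy $\theta(\xi)\le(A+1)\kappa\log(1/|t|)$. By Lemma~\ref{theta}(1) and \eqref{charts}, such a point has an $(n+1)$-chart $\Theta$ of size $|t|^{C\kappa}$. We choose $\Theta$ depending only on $\xi$. Let $Y_i$ be an analytic lift of $G_{n_i}\circ\Theta$ with $\|Y_i(0)\|=1$ and $\|Y_i-Y_i(0)\|\le1$, and put
\[
V=\det\Bigl(u_i\cdot\frac{\partial Y_i}{\partial z_j}(0)\Bigr)_{1\le i,j\le r}.
\]
Let $V_{\max}$ be the maximum of $|V|$ over vectors $u_i$ of norm at most $1$ annihilating $Y_i(0)$. By the definition of size, $V_{\max}\ge|t|^{C\kappa}$. We claim that $|V|$ is usually not much smaller.

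Suppose $v$ is nonarchimedean. Over the field containing $t$ and $\l$, the field of definition of $\xi$ has residual transcendence degree at most $r$. The equations $u_i\cdot Y_i(0)=0$ express $r$ entries of $(u_1,\dots,u_r)$ integrally in terms of the others. The residues of the others are therefore algebraically independent over the residue field of $\xi$. Up to a factor independent of $\bu$, $V$ is a polynomial in them defined over the field of $\xi$. So $|V|=V_{\max}$.

Suppose $v$ is archimedean. Consider the measure $\E\sum_{\xi\in\cC(t)}$ on pairs $(\bu,\xi)$, of total mass $Q$. By the coarea formula, the conditional law of $u_1,\dots,u_r$ given $\xi$ is the Gaussian law on the annihilators, weighted by $|V|^2$. The Gaussian mean of $|V|^2$ is $\gg V_{\max}^2$. So the pairs with $|V|<|t|V_{\max}$ have mass $O(|t|^2Q)$, and we discard them too.

For each remaining $\xi$, apply the inverse function theorem to the map with components $t\circ\Theta$ and $u_i\cdot Y_i$. It shows that $\xi$ extends to an analytic section of $\cC$ over a disc of radius $|t|^{C\kappa}$, with values in the chart. For large $B$ this disc contains $\l$, and by the Schwarz lemma the value $\xi'$ at $\l$ satisfies $d_{n+1}(\xi,\xi')\le|t|^{B/2}$. Thus each $g\circ f^i$ with $i\le n$ changes by at most $c_v$. Distinct sections have distinct values at $\l$, since $\cC$ is \'etale there.

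The matched points contribute $O((n+1)d^{-n}c_v)$ to $I(t)-I(\l)$. For the unmatched points in both fibers, including the discarded ones, use $|\chi_n|\ll(n+1)d^{-n}L$ and $L|t|^2\ll1$.
\end{proof}

Lemmas~\ref{psi} and \ref{compare} give Proposition~\ref{deep}. This completes the proof of Theorem~\ref{main}.

\section{A family with unbounded error}\label{example}

The notation of Sections~\ref{points} and \ref{proof} is no longer in force. Put $\rho=t^3$ and $\tau=t^{10}$.

\subsection{The clock}
A \emph{clock} is a sequence $\nu(n)\in\Z_{\ge0}^J$ such that $\nu(n+1)-\nu(n)$ is a vector $\delta(I)\in\{-1,0,1\}^J$ depending only on $I=\{j:\nu_j(n)=0\}$. This is the run of a counter machine, with the finite control encoded by counters taking the values $0$ and $1$.

We use a clock with eight distinguished counters, called \emph{gates}. A gate is \emph{open} when its value is $0$. Time is divided into phases $i=1,2,\dots$. Phase $i$ has parameters
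\[
k=k_i,\qquad R=2^{ik},\qquad k_{i+1}=R^2 .
\]
It begins with a pause of length at least $R^2$ and at most $O(R^2)$. Then comes the \emph{selection step}, at which the gate $g_{\rm s}$ is open. After $4k$ more steps comes the \emph{activation step}, at time $n_0=n_0(i)$, at which $g_{\rm a}$ is open. It is followed at once by $R$ \emph{cycles} of length $10k$. Numbering the times in a cycle $0,\dots,10k-1$, the other gates are open as follows:
\[
\begin{array}{c|c|c|c|c|c}
g_1&g_2&g_3&g_4&g_5&g_6\\ \hline
0&2k&[3k,6k]&[3k,4k]&[4k,5k-1]&10k-1
\end{array}
\]
Gates are open at no other times. From $5k$ steps before selection until the end of the phase, we require each gate to have value at least $k$ at all times whose distance from its open times is at least $k$. We then call it \emph{shut}.

Such a clock exists. During the pause the machine computes $R$ and $R^2$ by repeated doubling and raises the gates to $k$. Afterwards it measures blocks of $k$ steps by moving the contents of one counter to another. It lowers a gate during the $k$ steps before it opens, and raises it afterwards. The rule $\delta$ does not depend on $k_1$, which is an initial value. Note that $R^2\le n_0\ll R^2$.

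Define
\[
\Phi_j(\bc)=c_j\sum_I\tau^{\delta_j(I)}\Bigl(\prod_{l\in I}c_l\prod_{l\notin I}(1-c_l)\Bigr)^3.
\]
In a nonarchimedean field with $0<|t|<1$, say that $\bc$ \emph{encodes} $\nu$ if $c_j=\tau^{\nu_j}(1+\tau\hat c_j)$ with $|\hat c_j|\le1$. If $\bc$ encodes $\nu(n)$, then $\Phi(\bc)$ encodes $\nu(n+1)$, and the new $\hat c_j$ are polynomials over $\Z$ in $\tau$ and the old ones. Adding $\tau^3c_j^d/M$ to $\Phi_j$, with $|M|\ge|t|$, preserves the encoding. From now on the name of a gate also denotes its coordinate $c_j$. It is $1+O(\tau)$ when open, $O(\tau)$ otherwise, and $O(\tau^k)$ when shut. For elements of the field, $O(a)$ means absolute value at most $|a|$.

\subsection{The map}
Our affine coordinates are $\eta,y,\bb,x,z$ and $\bc,\alpha,\beta,W,S,P$. Put $B(a)=3a^2-2a^3$ and
\begin{align*}
M&=1-d\eta(1-\eta)+t^{-2}g_{\rm a}\alpha+g_6\beta(W/\rho-1),\\
\Psi_{\bc}&=\Phi((1-\eta)\bc+\bb),\\
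\Psi_\alpha&=(1-g_{\rm s})B(\alpha)+g_{\rm s}\eta(1-x),\\
\Psi_\beta&=(1-g_2)(1-g_3x)B(\beta)+g_2\alpha,\\
\Psi_W&=(1-g_4)W+g_4x,\\
\Psi_S&=\alpha\bigl((1-g_1)S+g_1(z^2-t^2)\bigr),\\
\Psi_P&=\alpha\bigl(P+g_6P(S-1)+g_{\rm a}/3\bigr).
\end{align*}
Fix $d\ge10$ larger than the degrees of all the $M\Psi_a$, and then fix $k_1$ large in terms of $d$. Define $f$ by
\begin{gather*}
\eta'=\frac{\eta^d}M,\qquad y'=\frac{y^d}M,\qquad b_j'=\frac{\eta^d\Phi_j(\bb/\eta)+\tau^3b_j^d}M,\\
x'=\frac{(1-x)^{d-2}\bigl(x^2-(1-g_5)(x-\rho S)\bigr)}{\rho M},\qquad z'=\frac{z^d}M+\alpha(g_{\rm a}y-g_6P),\\
a'=\Psi_a+\frac{\tau^3a^d}M\qquad(a=c_j,\alpha,\beta,W,S,P).
\end{gather*}
Its lift $F$ is obtained by multiplying by $M$ and homogenizing to degree $d$ with a variable $X_0$, so that $X_0'=X_0^dM$.

The map $F$ has no nontrivial zero over any field in which $6t\ne0$. Indeed, at a zero we first get $\eta=y=0$ and $\bb=0$. Every term containing the factor $M$ vanishes, because either $M=0$ or $X_0=0$. Hence $z,\bc,\alpha,\beta,W,S,P$ vanish. Then $X_0'=X_0^d$ gives $X_0=0$, and finally $x=0$.

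Let $Z$ be the line on which $x=x_0$ is free, $\eta=1$, $y=7/6$, $b_j=c_j=\tau^{\nu_j(0)}$, and the other coordinates vanish. We may take $\Sigma=\{0\}$. The negative powers of $t$ in $F$ are harmless, since multiplying $F$ by a power of $t$ does not change $\Delta_v$.

The ratios $\bb/\eta$ and $y/\eta$ evolve independently of $x_0$. At time $n$ the first encodes $\nu(n)$ and the second equals $(7/6)^{d^n}$. Informally, $\alpha$ selects the part of the line used in the current phase, $z$ carries a number of large height, and $\beta$ detects the points at which $W/\rho$ is a root of $S$ of high order. At these points $X_0$ is multiplied by that root.

\subsection{Chains}
In phase $i$ put
\[
q=2^k,\qquad D=d^{10k},\qquad \mu=2^kd^{-3k-1},\qquad s_0=(7/6)^{d^{n_0}},\qquad \Pi_0=1/3 .
\]
A \emph{chain} $\omega$ of length $|\omega|=j<R$ is a sequence of steps $l=0,\dots,j-1$. Each step is either a \emph{failure}, with $w_l=1$, or a \emph{success}, with a choice of $w_l\in\Qbar$ satisfying $w_l^q=s_l^2$. In both cases
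\begin{equation}\label{chain}
s_{l+1}=s_l^D/w_l-\Pi_l,\qquad \Pi_{l+1}=\Pi_ls_l^2 .
\end{equation}
Put $s_\omega=s_j$. Let $\Pr(\omega)$ be the product of a factor $1-\mu$ for each failure and $\mu/q$ for each success.

For a success we read $s_l^D/w_l$ as $s_l^{D-2}w_l^{q-1}$. Thus all these numbers are integral at primes $p\ge5$. Fix embeddings $\Qbar\subset\C_p$ and put $L_p(\omega)=-\log|s_\omega|_p$.

\begin{lemma}\label{arithmetic}
The numbers $s_\omega$ are nonzero, and the following hold.
\begin{enumerate}
\item $\sum_{p\ge5}\sum_{|\omega|=j}\Pr(\omega)L_p(\omega)\ge(D-2\mu/q)^jd^{n_0}\log3$.
\item $\sum_{p\ge5}\sum_\omega L_p(\omega)\le\exp(O(R^2))$.
\item For $p\ge5$, at most one $s_l$ along a chain is a $p$-adic nonunit.
\item There is a positive integer $A$ with $\log A\le\exp(O(kR))$ such that, for each $p\ge5$, the inequality $|s_\omega|_p<|A|_p$ holds for at most one chain of phase $i$ and for no chain of an earlier phase.
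\end{enumerate}
\end{lemma}

\begin{proof}
At the places $2,3,\infty$ the number $s_0$ is large. Induction gives $|\Pi_l|\le|s_l|$ and $|s_l|^3\le|s_{l+1}|\le2|s_l|^D$ there. At $3$, each step multiplies $\log|s_l|$ by exactly $D$ or $D-2/q$. The set of chains and the function $\Pr$ are Galois invariant, so the product formula gives (1) and (2).

If $s_l$ is the first nonunit at $p$, then $\Pi_l$ is a unit, so $s_{l+1}$ is a unit. All later $\Pi$ are nonunits, so all later $s$ are units. This proves (3).

For (4), let $s_0\in\C_3$ be arbitrary. We claim that a chain with $s_j=0$ satisfies $|s_{l+1}|<|\Pi_l|$ for all $l<j$. As long as these inequalities hold, $|s_l^D/w_l|=|\Pi_l|>1$, so that $|s_l|>1$ and $|\Pi_{l+1}|>1$. At a first index $l$ where the inequality fails, we would have $|s_{l+1}|>1$ and $|s_l|^2\le|s_{l+1}|$, hence $|\Pi_{l+1}|\le|s_{l+1}|^2$. The conditions $|s|>1$ and $|\Pi|\le|s|^2$ are preserved by \eqref{chain}, so $0$ would never be reached. This proves the claim.

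Thus $|s_l^D/w_l-\Pi_l|<|\Pi_l|$ and $|s_l|>1$ for $l<j$. This determines the type of step $l$. It also determines $w_l$, because the $q$-th roots of unity are distinct modulo $3$. So two chains which start at the same $s_0$ and differ at some step cannot both end at $0$.

Fix the lengths and step types of two chains, and the first step at which they differ. If both are successes there, express the difference by $\sum_{a<q}w^a\tilde w^{q-1-a}=0$. The condition that both chains end at $0$ is then an inconsistent system of $O(R)$ equations in $O(R)$ unknowns, including $s_0$. Its degrees are at most $D+q$ and its coefficients are bounded integers.

By \cite[Theorem~1]{KPS}, if $s$ integer polynomials in $n$ variables, of degree at most $\delta$ and logarithmic height at most $h$, have no common complex zero, then their ideal contains a nonzero integer $a$ with
\[
\log|a|\le4n(n+1)\delta^n\bigl(h+\log s+(n+7)\log(n+1)\,\delta\bigr).
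\]
For our systems this is $\exp(O(kR))$. Let $A$ be the product of these $|a|$ over the at most $R4^{R+1}$ systems, multiplied by $\prod_{p\ge5}|\prod_\omega s_\omega|_p^{-1}$, where $\omega$ runs over the chains of earlier phases. By (2), the last factor has logarithm at most $\exp(O(k))$. Pairs of chains of which one extends the other are covered by (3).
\end{proof}

\subsection{Orbits}
Work in a complete algebraically closed nonarchimedean field containing $\Qbar$, with $|6|=1$ and $0<|t|<1$. Subscripts on coordinates denote time, counted within the current cycle when a cycle is under discussion. A point $x_0$ is \emph{live at level $n$} if $|x_m|\le1$ for $m\le n$. A number within $|t|^{1/d}$ of $0$ or $1$ has that \emph{digit}. Put $u=x/\rho$.

A point is \emph{selected} in the first phase at whose selection step $x$ has digit $0$. A cycle \emph{succeeds} if it belongs to that phase and $x$ has digit $0$ at its times $3k,\dots,6k$. The point \emph{follows} a chain $\omega$ of that phase, of length $j$, if $s_0,\dots,s_{j-1}$ are units and the first $j$ cycles fail or succeed as $\omega$ prescribes, with $|u_{4k}-w_l|<1$ at each success.

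A live point is \emph{regular} if, whenever it follows a chain $\omega$ and its level is beyond time $k$ of the next cycle, we have
\begin{equation}\label{regular}
|s_\omega|\ge|t|\qquad\text{and}\qquad|S_k|\ge|t|^k\ \text{ in that cycle}.
\end{equation}

\begin{lemma}\label{orbit}
Up to its level, the orbit of a regular live point has these properties.
\begin{enumerate}
\item All coordinates have absolute value at most $1$, and $\bc$ encodes the clock. Each of $\eta,\alpha,\beta$ has a digit, and so does $x$ before the last time.
\item We have $M=1+O(t^2)$, with two exceptions. At the activation step of the phase in which the point is selected, $M=t^{-2}(1+O(t^2))$. At the last step of a successful cycle, $M=u_{4k}+O(t^7)$ and $|t|<|u_{4k}|\le1$.
\item If the point follows $\omega$, then in the next cycle $z_0=s_\omega+O(t^2)$, and $S_m=z_0^2-t^2+O(\tau)$ for $1\le m<10k$. In particular \eqref{regular} is automatic if $|s_\omega|>|t|$.
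\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on time. Both $\bc$ and $\bb/\eta$ encode the clock, and hence so does $(1-\eta)\bc+\bb$. Since $|\rho M|\le|t|$, the inequality $|x'|\le1$ forces $x$ to have a digit.

The formulas now show that $\alpha$ has digit $1$ exactly from the step after the point is selected until the next selection step. They also show that at time $6k+1$ of a cycle, $\beta$ has digit $1$ exactly when the cycle succeeds. We have $|\alpha'|\le\max\{|\alpha|^2,|g_{\rm s}|\}$ and $|\beta'|\le\max\{|\beta|^2,|g_2|\}$. So a digit $0$ becomes $O(\tau^k)$ after $k$ steps with the relevant gate shut. Similarly a digit $1$ becomes $1+O(\tau)$ within $k$ steps.

Before the point is activated, $M-\eta^d=O((1-\eta)^2)+O(t^7)$, so $\eta=1+O(t^7)$; also $z$ has digit $0$. Activation makes $|\eta|=|t|^2$, and afterwards $\eta=O(\tau)$. This proves (2) except at the end of a successful cycle.

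Consider a successful cycle and put $\sigma=|S_k|\ge|t|^k$. Since $g_1$ is shut, $|S_m|=\sigma$ for $k\le m\le9k$. For $3k\le m\le6k$, backward induction gives $|u_m|\le1$, and
\begin{equation}\label{u}
u_{m+1}=\frac{(1-\rho u_m)^{d-2}}{M}\Bigl(u_m^2-\frac{1-g_5}{\rho}(u_m-S_m)\Bigr).
\end{equation}
For $m\ge5k$ this gives $|u_m-S_m|\le|\rho|\max\{|u_{m+1}|,|u_m|^2\}$. Hence $|u_{5k+1}|\le\max\{\sigma,|\rho|^{k-1}\}=\sigma$, and
\begin{equation}\label{back}
|u_{5k}-S_{5k}|\le|\rho|\sigma .
\end{equation}
For $4k\le m<5k$ it gives
\begin{equation}\label{forward}
|u_{m+1}|\le\max\{|u_m|^2,\ |t|^7|u_m|,\ |t|^7\sigma\}.
\end{equation}
If $|u_{4k}|\le|t|$ or $|u_{4k}|<\sigma$, then \eqref{forward} gives $|u_{5k}|<\sigma$, contradicting \eqref{back}. Since $W=\rho u_{4k}+O(\tau)$ for the rest of the cycle, (2) follows, and $|M|\ge\sigma$.

Activation sets $z=s_0+O(t^2)$ and $P=1/3+O(t^2)$. Suppose a cycle begins with $z=s_l+O(t^2)$ and $P=\Pi_l+O(t^2)$. The formula for $S$ in (3) is immediate. If $s_l$ is a unit and the cycle succeeds, then $u_{4k}^q=s_l^2+O(t^2)$ by \eqref{u} and \eqref{back}. So the last step has $M=w_l+O(t^2)$ for a unique root $w_l$. Whether it fails or succeeds, the cycle performs \eqref{chain} modulo $t^2$.

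If instead $s_l$ is the first nonunit, then $|z|\le|s_l|$ throughout the cycle by \eqref{regular}. Also $|M|\ge\max\{\sigma,|t|\}\ge|s_l|^2$, so $|z^d/M|<1$. The next cycle thus begins with $z$ a unit and $|P|<1$. This persists, and $\sigma=1$ in the remaining cycles of the phase. In every case $z$ stays bounded by $1$, and the bounds on the other coordinates are clear.
\end{proof}

Suppose that all live points are regular up to level $n$. Then the points live at level $n$ form a finite union of closed discs. On these discs the coordinates up to time $n$ are analytic, $x_n$ maps each disc onto the unit disc, and $x_n$ has $d^n$ zeros in all.

Indeed, consider such a disc containing $\delta$ zeros of $x_m$. On it $|M|$ is constant, since $M$ has no zero. The reduction of $\rho Mx_{m+1}$ is $(1-x_m)^{d-2}x_m^2$ if $g_5$ is open, and $-(1-x_m)^{d-1}x_m$ otherwise. So $x_{m+1}$ has $d\delta$ zeros there, of which $2\delta$, respectively $\delta$, have digit $0$ at time $m$.

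Give each disc of level $n$ the probability $d^{-n}\#\{x_n=0\}$. These probabilities are compatible as $n$ varies, and successive digits of $x$ are independent. Thus selection in phase $i$ has probability
\[
\pi_i=d^{-1}(1-1/d)^{i-1}\gg2^{-i},
\]
and each cycle of that phase then succeeds with conditional probability $\mu$. This count and the next lemma apply equally within any one disc whose live points are regular.

\begin{lemma}\label{roots}
Condition on a live disc at time $k$ of a cycle, on which $|S_k|=\sigma$, and on the success of that cycle. Then the mean of $\log|u_{4k}|$ is $q^{-1}\log\sigma$. If $\sigma=1$, the residue of $u_{4k}$ is equidistributed among the $q$-th roots of the residue of $S_k$.
\end{lemma}

\begin{proof}
Within a live disc of level $4k$ with digits $0$ at times $3k,\dots,4k-1$, take a maximal disc on which $|u_{4k}|\le1$. Let it contain $\delta$ zeros of $u_{4k}$. On it $h=u_{5k}-S_{5k}$ has the same reduction as $u_{4k}^q-S_k$, so $h$ has $q\delta$ zeros.

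For $m\ge5k$, consider the set $|u_m-S_m|\le|\rho|\sigma$. By \eqref{u}, on each of its discs both $u_{m+1}$ and $u_{m+1}-S_{m+1}$ equal $-(u_m-S_m)/\rho$, up to a constant of size at most $\sigma$ and an error smaller than $\sigma$. Apply Rouch\'e's theorem repeatedly. Each maximal disc of $\{|h|\le|\rho|\sigma\}$ then contains as many successful zeros of $x_{6k+1}$ as zeros of $h$. By the count above, this accounts for all successful zeros. The assertion on residues follows.

By \eqref{forward}, $|h|=\sigma$ at every zero of $u_{4k}$. In particular $|u_{4k}|$ is constant on each of the discs just considered. The symmetry of the resultant of two Weierstrass polynomials now gives
\[
\sum_{h=0}\log|u_{4k}|=\sum_{u_{4k}=0}\log|h|=\delta\log\sigma.\qedhere
\]
\end{proof}

In particular, if $s_0,\dots,s_{j-1}$ are units, then $\omega$ is followed with probability $\pi_i\Pr(\omega)$. We next show that all points following $\omega$ have nearly the same value of $S$.

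\begin{lemma}\label{rigid}
Let $p\ge5$ and let $\omega$ be a chain of length $j$ whose entries lie in $\Z_p$ and whose terms $s_0,\dots,s_{j-1}$ are units. There is a series
\[
S^*=(s_\omega+t^2h_1)^2-t^2+t^{10}h_2,\qquad h_1,h_2\in\Z_p[[t]],
\]
such that for every $t\in\C_p$ with $0<|t|<1$, every live point following $\omega$ has $S_k=S^*(t)+O(t^{2k})$ in the next cycle.
\end{lemma}

\begin{proof}
Call a quantity \emph{negligible} if it is $O(t^{2k})$. Call it \emph{rigid} if it differs negligibly from a series in $\Z_p[[t]]$ which is independent of $t$ and of the point following $\omega$. Rigid quantities form a ring containing the inverses of its elements of absolute value $1$. Suppose a recursion has rigid coefficients, preserves a disc centered at $0$ or $1$, and contracts it by the factor $|\rho|$. Then any orbit in that disc is rigid after $k$ steps, by comparison with the orbit of the center.

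All gates are shut from $5k$ to $k$ steps before selection. During this time $\alpha$ and $1-\eta$ become negligible, and then so do $M-1,z,S,P$. The recursion for the $\hat c_j$ then contracts by $|\tau|$, so they become rigid. Selection affects the other quantities just listed only negligibly. Once $g_{\rm s}$ is shut again, $\alpha$ obeys a contracting recursion near $1$. So it is rigid before $g_{\rm a}$ ceases to be shut.

From then on, $\eta,y,\bb,\hat c_j,\alpha,z,S,P$ stay rigid as long as $1/M$ does. At activation $t^2M$ is a rigid unit, and at the other times in question $M$ is a unit. So it suffices to show that $g_6\beta(W/\rho-1)$ is rigid. It is negligible except between times $9k-1$ and $11k-1$, counted from the start of one of the first $j$ cycles. If that cycle fails, then $\beta=O(\tau^k)$ in this interval, and the term is still negligible.

Suppose the cycle succeeds. The coefficients in \eqref{u} are rigid. When $g_5$ is not open, Hensel's lemma expresses $u_m$ as an integral power series in $\rho u_{m+1}$. Working backwards from $|u_{6k}|\le1$, we find that $u_{5k}$ is rigid. For $4k\le m<5k$, the value $u_m$ is a simple root of \eqref{u}, whose residue is a prescribed power of $w_l\in\Z_p^\times$. So these values are rigid, and then so are those with $3k\le m<4k$.

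While $g_4$ is open, the recursion for $W/\rho$ contracts by $|\tau|$ and has rigid input. Hence $W/\rho$ is rigid from time $4k+1$ through time $11k$, since $g_4$ is shut from time $5k$. Finally $g_2$ and $g_3$ are shut from $7k$ to $11k$, so $\beta$ is rigid from $8k$ to $11k$. This completes the induction.

Thus $z_0$ and $S_k$ are rigid in the cycle after $\omega$. Points following $\omega$ exist for every $t$, by Lemma~\ref{roots}. Letting $t\to0$ in Lemma~\ref{orbit}(3) gives the shape of $S^*$.
\end{proof}

\section{Proof of the lower bound}\label{proofsharp}

Fix a large $i$, and let $n$ be the time of the selection step of phase $i+1$. Then $n\ge2^{R^2}$. Work in a field as in Lemma~\ref{orbit}, put $L=\log(1/|t|)$, and let $\langle\cdot\rangle$ denote the mean over live discs. We write $E(t)$ for the function $E_v$ of Section~\ref{generic} in this field.

\begin{lemma}\label{formula}
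If all live points are regular up to level $n$, then
\[
E(t)=-\frac{3\log|t|}{d-1}+\sum_{m<n}d^{-m-1}\langle\log|M_m|\rangle+O(d^{-n}L),
\]
with an implied constant independent of the field.
\end{lemma}

\begin{proof}
The Nullstellensatz over $\Z[1/6][t^{\pm1}]$ gives $|g|\ll L$ uniformly, so $E=E[F^n]+O(d^{-n}L)$. In $R_n$, multiply by $t$ all entries of the first generic vector except the coefficient of $x$. This changes $\E\log|R_n|$ by at most $d^nL$.

The first argument of the resultant is now a polynomial in $x_0$ of degree $d^n$. Its leading coefficient has absolute value $|\rho|^{-(d^n-1)/(d-1)}$. On each live disc it is a unit multiple of $X_{0,n}(x_n+O(t))$, so it has as many zeros there as $x_n$. These are all its zeros. At each of them,
\[
\log\|F^n\|=\log|X_{0,n}|=\sum_{m<n}d^{n-1-m}\log|M_m| .
\]
The expression of the resultant as a product over the zeros gives the formula.
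\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
For the $t$-adic absolute value all $s_\omega$ are units. So every live point is regular, and successful cycles contribute nothing in Lemma~\ref{formula}. In that field $E(t)=\gamma_0\log|t|$. The activation steps contribute the same multiple of $\log|t|$ in every field. Subtracting, we get for $p\ge5$ and every $t$ satisfying the hypothesis of Lemma~\ref{formula}
\begin{equation}\label{loss}
\Delta_p(t)=\sum_m d^{-m-1}\langle-\log|M_m|\rangle+O(d^{-n}L).
\end{equation}
Here $m<n$ runs over the last steps of cycles. Every term of the sum is nonnegative.

Let $\mathcal P$ be the finite set of primes $p\ge5$ for which some chain $\omega_p$ of phase $i$ has $|s_{\omega_p}|_p<|A|_p$. By Lemma~\ref{arithmetic}(4) this chain is unique. It is therefore fixed by the Galois group of $\Q_p$, and its entries lie in $\Z_p$. By Lemma~\ref{arithmetic}(3), Lemma~\ref{rigid} applies to it.

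Put $s=s_{\omega_p}$. Then $S^*(s\zeta)/s^2\equiv1-\zeta^2\pmod s$, so this series has a simple zero $\zeta_0\in\Z_p^\times$. Every $t\in\Z_p$ with
\begin{equation}\label{congruence}
t\equiv s(\zeta_0+s^{k-2})\pmod{s^k}
\end{equation}
satisfies $|t|=|s|$ and $|S^*(t)|=|t|^k$. Every other chain of phase at most $i$ has $|s_\omega|\ge|A|>|t|$. Hence all live points are regular up to level $n$.

In \eqref{loss}, keep only the points which follow $\omega_p$ and whose next cycle succeeds. That cycle ends at time $n_0+10k(|\omega_p|+1)$. Put $c(\omega)=\Pr(\omega)D^{-|\omega|-1}$. By Lemma~\ref{roots} with $\sigma=|t|^k$,
\begin{equation}\label{gain}
\Delta_p(t)\ge\frac{\pi_i\,\mu\,k}{q\,d^{n_0+1}}\,c(\omega_p)L_p(\omega_p)-O\bigl(d^{-n}L_p(\omega_p)\bigr).
\end{equation}

Let $\l_i$ be the least positive integer satisfying \eqref{congruence} for all $p\in\mathcal P$. By Lemma~\ref{arithmetic}(2),
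\begin{equation}\label{height}
h(\l_i)\le k\exp(O(R^2)),
\end{equation}
and the error terms in \eqref{gain} have bounded sum. Since $\sum_\omega c(\omega)\le1$, parts (1) and (4) of the same lemma give
\begin{align*}
\sum_{p\in\mathcal P}c(\omega_p)L_p(\omega_p)&\ge\sum_{p\ge5}\sum_\omega c(\omega)L_p(\omega)-\log A\\
&\ge d^{n_0}\log3\cdot\frac q{2\mu}\Bigl(1-\Bigl(1-\frac{2\mu}{qD}\Bigr)^R\Bigr)-\log A .
\end{align*}
As $i\to\infty$ we have $R\mu/(qD)=2^{ik}d^{-13k-1}\to\infty$. Also $\log A=o(d^{n_0})$, because $n_0\ge R^2$. So for large $i$ the right-hand side is at least $d^{n_0}q/(4\mu)$.

Use \eqref{gain} at the primes in $\mathcal P$ and \eqref{lower} at all other places. Proposition~\ref{decomposition} gives
\[
\cE(\l_i)\ge\frac{\pi_ik_i}{4d}-O(1)\gg2^{-i}k_i .
\]
Canonical heights are nonnegative, so also $h(\l_i)\gg2^{-i}k_i$. Since $k_{i+1}\ge4^{k_i}$, it follows that $i2^i=o(\log_{(m)}h(\l_i))$ for each fixed $m$. Finally, \eqref{height} gives $\log\log h(\l_i)\ll ik_i$, and therefore
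\[
\cE(\l_i)\gg\frac{\log\log h(\l_i)}{i\,2^i}.
\]
This proves the stated inequality.

A Weil height on $\bP^1$ is a real multiple of $h$ up to a bounded function. Here $\cE$ is unbounded, and it is $o(h)$ by Theorem~\ref{main}. So $\l\mapsto\hhat_{f_\l}(Z_\l)$ is not a Weil height.
\end{proof}

\end{document}
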